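\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemm}[Thm]{Lemma}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{Defn}[Thm]{\bf Definition}
\newtheorem*{Rmk}{\bf Remark}
\newcommand{\eps}{\epsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title[Stable ergodicity in the $C^2$ topology]{Stable Ergodicity in the $C^2$ Topology\\ without Center Bunching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The unstable holonomy of a partially hyperbolic diffeomorphism is usually not differentiable. We show that after a $C^2$ small volume preserving perturbation, and possibly a reversal of time, it can be linearized in a stable direction on a set of positive volume, and that this can replace center bunching in the Hopf argument. Consequently, ergodicity is open and dense in the $C^2$ topology among stably accessible, volume preserving, partially hyperbolic diffeomorphisms.
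\end{abstract}

\maketitle

\section{Introduction}

Pugh and Shub conjectured that ergodicity holds on an open and dense set of $C^2$, volume preserving, partially hyperbolic diffeomorphisms \cite{PS,PS2}. Their plan was to show that accessibility is common and then to derive ergodicity from it. The second step is hard because the strong holonomies are only H\"older in the center direction. Under center bunching the strong bundles are differentiable along the center \cite{PSW}, and under that hypothesis accessibility does imply ergodicity \cite{GPS,PS2,BW}. The conjecture is known when the center has dimension one \cite{RRU}, and in general if density is understood in the $C^1$ topology \cite{ACW}.

Two recent announcements, reported in \cite{RH}, together give the analogous statement in the $C^r$ topology for every $r>2$. Feng and Zhu \cite{FZ} have announced the $C^r$ density of stable accessibility. Burns, F.~Rodriguez Hertz, J.~Rodriguez Hertz, Ures and Wilkinson \cite{BRRUW} have announced that ergodicity is $C^r$ open and dense among stably accessible diffeomorphisms.

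Here we prove the second of these statements for $r=2$, the class in which the conjecture was posed. This exponent is a borderline. When the stable and unstable rates agree, a quadrilateral of strong leaves with sides $\ell$ is expected to miss closing up by about $\ell^2$ in a neutral direction. That is also the order of the displacement which a $C^2$ small perturbation can produce at scale $\ell$. Our remedy is to make the rates disagree, and then to use a criterion for ergodicity that needs only the direction of time which the disagreement favors. The results are stated in the next section and proved in the following ones.

\section{Statements of Results}\label{s.results}

Let $M$ be a closed connected Riemannian manifold of dimension $D$, with volume $m$ of total mass one. Fix positive integers $u,c,s$ with sum $D$. Let $\cP$ be the set of $C^2$ diffeomorphisms that preserve $m$ and are partially hyperbolic with a splitting
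$$TM=E^u\oplus E^c\oplus E^s$$
of these dimensions. Partial hyperbolicity is meant in the pointwise sense of \cite{PSW}, and neither bunching nor dynamical coherence is assumed. We give $\cP$ the $C^2$ topology, in which it is a Baire space. A diffeomorphism is \emph{accessible} if any two points are joined by a path made of finitely many arcs in leaves of the strong foliations $W^s$ and $W^u$.

\begin{ThmA}
Let $\mathcal O\subset\cP$ be an open set in which the accessible diffeomorphisms are dense. Then $\mathcal O$ has an open and dense subset all of whose elements are ergodic, and in fact have the Kolmogorov property. In particular, stable ergodicity is $C^2$ dense among the stably accessible elements of $\cP$.
\end{ThmA}

Thus the Pugh--Shub conjecture in the $C^2$ topology follows from the density of accessibility in $\cP$. That density is the case $r=2$ of the accessibility conjecture, the subject of the announcement \cite{FZ}. We neither prove it nor use it.

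Theorem A comes from a local statement with no accessibility hypothesis. By a \emph{Pinsker set} we mean an element of the Pinsker $\sigma$-algebra. Invariant sets are Pinsker sets, and the Kolmogorov property says that every Pinsker set has measure $0$ or $1$.

\begin{ThmB}
For $f$ in an open and dense subset of $\cP$ there are a ball $V\subset M$ and a neighborhood $\mathcal V$ of $f$ such that, for each $g\in\mathcal V$, every Pinsker set of $g$ either contains $V$ or misses $V$, modulo a null set.
\end{ThmB}

Theorem B in turn follows from a criterion, Theorem~\ref{t.local}, which applies where the fastest unstable rate exceeds the slowest stable rate. To arrange this inequality, or the same one for $f^{-1}$, we use the function
$$I(f)=\frac1u\int\log J^uf\,dm+\frac1s\int\log J^sf\,dm ,$$
where $J^uf$ and $J^sf$ are the Jacobians of $f$ along $E^u$ and $E^s$.

\begin{ThmC}
The function $I$ is nonzero on an open and dense subset of $\cP$.
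\end{ThmC}

In \cite{PSW} an inequality between rates makes a series converge, and its sum is a partial derivative of $E^u$. In Section~\ref{s.blocks} the inequality above plays the same role. It gives a linearized unstable holonomy, defined on the slowest stable vectors and taken modulo the expanding directions. We call a point \emph{twisting} if these vectors, so transported, span the center directions that do not expand. Section~\ref{s.local} shows that twisting implies local ergodicity, and Section~\ref{s.perturb} shows that twisting is generic.

Several ideas come from elsewhere. Comparing densities at successive scales by means of short paths along the strong leaves is the mechanism of \cite{BRRUW}, which we know only from its description in \cite{RH}. We compare tubes that keep a fixed length in the expanding directions, so that only one direction of time is needed. Lyapunov exponents replace uniform bunching in \cite{ABW}. Twisting is a first order relative of the conditions on templates in \cite{TZ,EPZ}. The perturbation in Theorem C descends from those of Shub and Wilkinson \cite{SW} and Baraviera and Bonatti \cite{BB}.

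We use the following standard facts. For the first three see \cite{BP,HPS,BW}. Each element of $\cP$ has a $C^2$ bounded open neighborhood $\cU$ on which they hold with uniform constants $C>0$ and $\theta,\nu\in(0,1)$.

\begin{itemize}
\item[(F1)] The three bundles are $\theta$-H\"older. They and the local strong leaves depend continuously on $f$. The map $f^k$ contracts stable leaves, and $f^{-k}$ contracts unstable leaves, by a factor $C\nu^k$.
\item[(F2)] If $f,g\in\cU$ agree near the first $N$ points of the forward orbit of $x$, then their stable spaces at $x$ are $C\nu^N$-close. The same holds for inverses and unstable spaces.
\item[(F3)] Local strong holonomies between uniformly transverse $C^{1,1}$ discs are absolutely continuous. The Jacobian is $1+O(t^\theta)$, where $t$ is the distance in the Grassmann bundle between the tangent planes of the discs at a point and at its image. Hence in a foliation box $m$ is the product of transverse volume and leaf volume, with a positive H\"older density.
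\item[(F4)] For almost every $z$, each positive Lyapunov exponent determines a Pesin manifold tangent to the sum of the Oseledets spaces with at least that exponent. A given null set meets these manifolds in sets of zero leaf volume, for almost every $z$ \cite[Chapter 8]{BaP}.
\item[(F5)] A Pinsker set agrees mod $0$ with a measurable union of global Pesin stable manifolds, and also with a measurable union of global Pesin unstable manifolds \cite[Theorem B]{LY}. These manifolds are saturated by $W^s$ and by $W^u$ respectively.
\end{itemize}

\section{Unbalancing the Rates: Proof of Theorem C}\label{s.unbalance}

A perturbation supported in a small ball is hard to analyze at the points that return to the ball. We first show that there are few of them.

\begin{Lemm}\label{l.returns}
Given $f\in\cP$ and $\beta\in(0,1)$, there are $k_0$ and $C$ such that for all $k\ge k_0$ and $\ell>0$,
$$m\{x: d(f^kx,x)\le\ell\}\le C\ell^{2-\beta}.$$
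\end{Lemm}

\begin{proof}
Call this set $R(\ell)$. Let $L$ be a large constant and put $r=L\ell$. Choose $x$ at random with law $m$, then $x'$ uniformly in the stable disc $W^s_r(x)$, and then $x''$ so that $f^kx''$ is uniform in $W^u_r(f^kx')$. By (F3) and the invariance of $m$, the law of $x''$ is at least $m/4$ when $r$ is small.

If $k$ is large and $x''\in R(\ell)$, then $x\in R(4r)$. Fix such an $x$ and use the exponential chart at $x$. Let $b$ be the $E^s(x)$-component of $x'-x$, and let $a$ be the $E^u(x)$-component of $f^kx''-f^kx'$. Then
$$f^kx''-x''=f^kx-x+a-b+O(\nu^kr+r^{1+\theta}).$$
The error is at most $\ell$ if $k\ge k_0(L)$ and $\ell\le\ell_0(L)$. So the event $x''\in R(\ell)$ confines $(a,b)$ to a set of diameter $O(\ell)$. The pair $(a,b)$ has density $O(r^{-u-s})$, and $u+s\ge2$. Therefore
$$m(R(\ell))\le C_1L^{-2}\,m(R(4L\ell)),$$
with $C_1$ independent of $L$ and $k$. Fix $L$ with $C_1L^{-2}\le(4L)^{\beta-2}$ and iterate.
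\end{proof}

In particular, the periodic points of $f$ form a null set.

\begin{proof}[Proof of Theorem C]
By (F1), $I$ is continuous. Suppose that it vanishes on a neighborhood of $f$. We construct two random perturbations of $f$ for which the mean values of $I$ differ.

Apply Lemma~\ref{l.returns} with $\beta=\theta/2$. Take a nonperiodic point $p$ and volume preserving coordinates on a small neighborhood $V$ of $p$, such that $\partial_1\in E^u(p)$, $\partial_2\in E^c(p)$, and $f^kV\cap V=\emptyset$ for $0<\abs k<k_0$. Fix a smooth function $\chi$ supported in $(-1,1)$ with $\chi(0)=1$. For $q$ in a fixed closed cube in $V$ and small $\ell$, write $y=(x-q)/\ell$ and set
$$Z(x)=\ell\,\chi(\abs y^2)\,(y_1\partial_2-y_2\partial_1),\qquad \psi(x)=y_1^2+y_2^2 .$$
The flow $\varphi^t$ of $Z$ preserves $m$ and $\psi$. For $i\in\{0,1\}$ and an angle $\vartheta$, define
$$h(x)=\varphi^{t}(x),\qquad t=\delta\ell\sin\alpha,\qquad \alpha=\vartheta+i\,\psi(x).$$
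Then $h$ is a diffeomorphism supported in the ball $B(q,\ell)$, its inverse is obtained by adding $\pi$ to $\vartheta$, and
\begin{equation}\label{e.Th}
T_xh=T_x\varphi^t\circ(\Id+i\,\delta\ell\cos\alpha\;Z\otimes d\psi).
\end{equation}
So $h$ preserves $m$. Its distances to the identity in $C^0$, $C^1$ and $C^2$ are $O(\delta\ell^2)$, $O(\delta\ell)$ and $O(\delta)$. Fix $\delta$ so small that $g=f\circ h$ always has $I(g)=0$.

Let $\omega^u$ be the $u$-form, defined up to sign, that has kernel $E^c_f\oplus E^s_f$ and restricts to the volume form on $E^u_f$. For a $u$-plane $P\subset T_xM$ near $E^u_f(x)$, put
$$j^u(h,x,P)=\log\left|\frac{h^*\omega^u|_P}{\omega^u|_P}\right| .$$
Define $j^s$ in the same way, exchanging $u$ and $s$. These functions vanish for $x\notin B(q,\ell)$, are $O(\ell^\theta)$, and are uniformly Lipschitz in $P$. Since $f^*\omega^u=\pm J^uf\,\omega^u$, the function $\log J^ug(x)$ is $g$-cohomologous to $\log J^uf(hx)+j^u(h,x,E^u_g(x))$. The same holds for $s$, and there we change variables by $h$. This gives
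$$I(g)=\frac1u\int j^u(h,x,E^u_g(x))\,dm-\frac1s\int j^s(h^{-1},x,Tf^{-1}E^s_g(fx))\,dm .$$

Let $N=\lceil\log^2\ell\rceil$ and $x\in B(q,\ell)$. If $f^kx\notin B(q,\ell)$ for $0<\abs k\le N$, then by (F2) the two planes in this formula are within $O(\ell^3)$ of $E^u_f(x)$ and $E^s_f(x)$. By Lemma~\ref{l.returns}, the other points $x$ lie in a set of measure $O(N\ell^{2-\theta/2})$ that does not depend on $q$. Hence
\begin{equation}\label{e.I}
I(g)=\frac1u\int j^u(h,x,E^u_f(x))\,dm-\frac1s\int j^s(h^{-1},x,E^s_f(x))\,dm+\text{error},
\end{equation}
where the mean over $q$ of the absolute error is
$$O\big(\ell^D(\ell^3+N\ell^{2+\theta/2})\big)=o(\ell^{D+2}).$$

By \eqref{e.Th},
$$j^u(h,x,E^u_f(x))=j^u(\varphi^t,x,E^u_f(x))+\log\big(1+i\,\delta\ell\cos\alpha\;b^u(x,t)\big).$$
Here $b^u=d\psi(\Pi Z)$, where $\Pi$ is the projection onto $E^u_f(x)$ along the kernel of $(\varphi^t)^*\omega^u$, with $t$ held constant. Now fix $x$ and $q$ and let $\vartheta$ be uniform. Then $\alpha$ is uniform, so the first term has exactly the same mean for $i=0$ and for $i=1$. This is how the roughness of the splitting cancels. The second term vanishes for $i=0$. For $i=1$, the symmetry $\alpha\mapsto\pi-\alpha$ shows that its mean is the mean of
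$$\tfrac12\log\big(1-\delta^2\ell^2\cos^2\alpha\;b^u(x,t)^2\big).$$
The stable term in \eqref{e.I} is treated in the same way, with a function $b^s$. If $V$ is small, then $b^u$ is uniformly close to $-2\chi(\abs y^2)y_1y_2$ and $b^s$ is uniformly close to $0$. So the means of $I(g)$ over $(q,\vartheta)$ for $i=0$ and $i=1$ differ by at least $c_0\delta^2\ell^{D+2}-o(\ell^{D+2})$, with $c_0>0$. For small $\ell$ this contradicts $I(g)=0$.
\end{proof}

\section{Linearizing the Unstable Holonomy}\label{s.blocks}

Fix a neighborhood $\cU$ on which (F1)--(F3) hold. We write $x_k=f^{-k}x$.

\subsection{Blocks}
A \emph{type} consists of a positive integer $K$, positive rationals $\lambda,\mu,\kappa$ with
$$\kappa\le\min\{\theta,\ \mu,\ \lambda-\mu,\ 1/\lambda\},$$
and a decomposition $\mathbb R^D=R_1\oplus\dots\oplus R_5$ into coordinate subspaces, with $0<\dim R_1\le u$ and $R_4\ne0$. There are countably many types. To the five summands we attach, in order, the sets of exponents
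\begin{equation}\label{e.bands}
\{\lambda\},\qquad[\kappa,\lambda-\kappa],\qquad[-\mu+\kappa,0],\qquad\{-\mu\},\qquad[-1/\kappa,-\mu-\kappa].
\end{equation}
We put
$$X=R_1\oplus R_2,\qquad Y=R_3\oplus R_4\oplus R_5,\qquad c'=\dim R_3 .$$
The number $\eps>0$ depends only on $\kappa$ and $D$, and is small enough for finitely many inequalities below. The constants implied in $O(\eps)$ also depend only on $\kappa$ and $D$. Constants called $C$ may depend on the type and on $\cU$.

\begin{Defn}
The \emph{block} $\Lambda(f)$ of a given type is the set of $z\in M$ for which there are linear isomorphisms $L_k:\mathbb R^D\to T_{z_k}M$, $k\ge0$, such that:
\begin{itemize}
\item[(i)] $\norm{L_k^{\pm1}}\le Ke^{\eps k}$ and $L_k(R_4\oplus R_5)=E^s(z_k)$;
\item[(ii)] the map $A_k=L_{k-1}^{-1}\circ Tf\circ L_k$ preserves each $R_i$, and the logarithms of its singular values on $R_i$ lie within $\eps$ of the $i$th set in \eqref{e.bands}.
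\end{itemize}
\end{Defn}

Suppose that $I(f)>0$. Then on a set of positive measure the largest exponent in $E^u$ and the largest exponent in $E^s$ have positive sum. Almost every such point lies in a block. Indeed, choose $\kappa$ small compared with all the relevant gaps, choose $\lambda$ and $-\mu$ within $\eps/2$ of those two exponents, and apply the Oseledets--Pesin reduction theorem \cite{BaP}. So some block of $f$ has positive measure.

For $z\in\Lambda(f)$ there are charts $\Phi_k$ with $\Phi_k(0)=z_k$, such that $\Phi_k^{\pm1}$ have $C^{1,1}$ size at most $Ce^{O(\eps)k}$, and diffeomorphisms $F_k$ of $\mathbb R^D$ that represent $\Phi_{k-1}^{-1}\circ f\circ\Phi_k$ on the unit ball, with these properties:
\begin{itemize}
\item[(a)] $\norm{DF_k-A_k}=O(\eps)$, and $DF_k$ is $\eps$-Lipschitz;
\item[(b)] on the unit ball, $E^s$ makes an angle $O(\eps)$ with $R_4\oplus R_5$;
\item[(c)] $F_k(X)=X$.
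\end{itemize}
This is Pesin's construction. The charts $\exp_{z_k}\circ\,r_kL_k$, with $r_k=r_0e^{-6\eps k/\kappa}$ and $r_0$ small, give (a) and (b) after the nonlinear terms are cut off. The graph transform then gives invariant graphs over $X$. Because $A_k$ expands $X$ while $\norm{A_k|_Y}\le e^\eps$, it preserves a small bound on the Lipschitz constant of their derivatives. Subtracting these graphs gives (c).

Let $W(z)$ be the image under $\Phi_0$ of the ball of radius $1/2$ in $X$, and for $x\in W(z)$ let $X(x)=T_xW(z)$. We apply the Hadamard--Perron theorem \cite{HPS} along the backward orbit of $x$, at the gaps that follow $R_1$ and $R_4$. It gives the following objects.
\begin{itemize}
\item[(d)] A $C^1$ disc $\Gamma(x)\subset W(z)$ through $x$, nearly parallel to $R_1$, which $f^{-k}$ contracts by a factor $Ce^{-(\lambda-O(\eps))k}$.
\item[(e)] A subspace $G(x)\subset T_xM$, nearly parallel to $X\oplus R_3\oplus R_4$, on which $\norm{Tf^{-k}}\le Ce^{(\mu+O(\eps))k}$.
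\end{itemize}
The spaces $T_x\Gamma(x)$, $X(x)$ and $G(x)$ consist of all vectors whose backward growth exponent is less than $-\lambda+\kappa/2$, $-\kappa/2$ and $\mu+\kappa/2$, respectively. So they do not depend on the charts.

If a vector tangent to $\Gamma(x)$ were not in $E^u$, then by domination all of $E^u$ would also be tangent to $\Gamma(x)$, contrary to $\dim R_1\le u$. Hence $\Gamma(x)\subset W^u(x)$. Also $G(x)$ is transverse to $E^s(x)$, and
$$\Sigma(x)=G(x)\cap E^s(x)$$
has dimension $\dim R_4$. It is the space of slow stable vectors. Finally, fix a small $r>0$, depending only on the type and $\cU$, and put
$$\Gamma_r(z)=\Big\{z':\ \sup_{k\ge0}e^{(\lambda-\kappa/2)k}\,d(z_k,z'_k)<r\Big\}.$$
This is an open neighborhood of $z$ in $\Gamma(z)$. For almost every $z\in\Lambda(f)$, the discs $W(z)$ and $\Gamma(z)$ are open pieces of Pesin manifolds, so (F4) applies to them.

\subsection{Twisting}
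Let $x\in W(z)$, $x'\in\Gamma(x)$ and $v\in G(x')$. Let $\iota_k$ be parallel translation from $x'_k$ to $x_k$, and set
$$H_kv=Tf^k\,\iota_k\,Tf^{-k}v\quad\bmod X(x).$$
By (a) and (c), the map that $Tf^k$ induces from $T_{x_k}M/X(x_k)$ to $T_xM/X(x)$ has norm at most $Ce^{O(\eps)k}$. Since $Tf$ is Lipschitz, (d) and (e) give
$$\norm{H_{k+1}-H_k}\le Ce^{O(\eps)k}\,e^{-\lambda k}\,e^{\mu k}.$$
As $\lambda-\mu\ge\kappa$, there is a limit
\begin{equation}\label{e.H}
H=H(x,x'):G(x')\to T_xM/X(x),\qquad\norm{H-H_k}\le Ce^{-\kappa k/2}.
\end{equation}
The limit and the bound are the same if $\iota_k$ is replaced by translation in the chart $\Phi_k$. We write $[Hv]$ for the class of $Hv$ in the $c'$-dimensional space $T_xM/(X(x)+E^s(x))$. To compare nearby quotient spaces, we identify them with orthogonal complements.

\begin{Defn}
For $z\in\Lambda(f)$, let $\cT(z)$ be the span of the vectors $[H(z,z')v]$ with $z'\in\Gamma_r(z)$ and $v\in\Sigma(z')$. The \emph{defect} of $z$ is $c'-\dim\cT(z)$, and $z$ is \emph{twisting} if its defect is $0$. We write $\Lambda^j(f)$ for the set of points of $\Lambda(f)$ whose defect is at least $j$.
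\end{Defn}

\begin{Lemm}\label{l.closed}
For each $j\ge0$, the set $\{(f,z):z\in\Lambda^j(f)\}$ is closed in $\cU\times M$. The objects $\Gamma(x)$, $X(x)$, $G(x')$ and $H(x,x')$ depend continuously on $(f,z,x,x')$.
\end{Lemm}

\begin{proof}
Suppose that $(f^{(i)},z^{(i)})\to(f,z)$, with $z^{(i)}\in\Lambda(f^{(i)})$. Along a subsequence the frames $L_k$ converge for every $k$, so $z\in\Lambda(f)$. The discs and subspaces have fixed dimensions and uniform size, and their backward growth bounds pass to limits. Since these bounds characterize them, they converge to the corresponding objects for $f$. Each $H_k$ is continuous, and the convergence in \eqref{e.H} is uniform, so $H$ is continuous. Thus a basis of $\cT(z)$ is approximated by vectors of $\cT(z^{(i)})$, and the defect cannot drop in the limit.
\end{proof}

The same objects hardly depend on the distant past.

\begin{Lemm}\label{l.memory}
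Let $z\in\Lambda(f)$ and $z'\in\Gamma_r(z)$. There is $\gamma>0$ such that the following holds for large $N$. Suppose that $g\in\cU$, that $z\in\Lambda(g)$, and that $g^{-1}=f^{-1}$ near $z_k$ and $z'_k$ for $0\le k<N$. Then there is $z''\in\Gamma^g_r(z)$ such that $z''$, $X^g(z)$, $G^g(z'')$ and $H^g(z,z'')$ are within $e^{-\gamma N}$ of $z'$, $X(z)$, $G(z')$ and $H(z,z')$.
\end{Lemm}

\begin{proof}
Use the charts for $g$, and let $z''\in\Gamma^g(z)$ have the same $R_1$-coordinate as $z'$. Then $z'-z''$ lies in a backward invariant cone about $R_2\oplus Y$. In $N$ steps it therefore shrinks by a factor no smaller than $C^{-1}e^{-(\lambda-\kappa+O(\eps))N}$. But after $N$ steps both points are within $Ce^{-(\lambda-\kappa/2)N}$ of $z_N$. So $d(z',z'')\le Ce^{-\kappa N/4}$. By (d), only a bounded number of indices $k$ matter in the definition of $\Gamma^g_r(z)$. Hence $z''\in\Gamma_r^g(z)$ for large $N$.

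The same cone argument applies to vectors. A unit vector that obeys the backward growth bound of $X^g$ or of $G^g$ at time $k$ lies within $Ce^{-\kappa k/4}$ of that space. Take $k=\lfloor\gamma_1N\rfloor$, with $\gamma_1$ so small that $Tg^{-k}$ at $z''$ and $Tf^{-k}$ at $z'$ are exponentially close. This gives the assertion for $X$ and $G$. Finally take $k=\lfloor\gamma_2N\rfloor$, with $\gamma_2$ so much smaller that $H_k^g$ and $H_k$ are exponentially close, and apply \eqref{e.H}.
\end{proof}

\section{Twisting Implies Local Ergodicity}\label{s.local}

\begin{Thm}\label{t.local}
Suppose that $z^*\in\Lambda(f^*)$ is twisting. There is $R>0$ with the following property. If $f$ is close to $f^*$ and $B$ is a Pinsker set of $f$, then for almost every $z\in\Lambda(f)$ in a fixed neighborhood of $z^*$, the set $B$ either contains or misses the ball of radius $R$ about $z$, modulo a null set.
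\end{Thm}

By Lemma~\ref{l.closed} there is a small $r_1>0$ such that the following holds whenever $z\in\Lambda(f)$ and $(f,z)$ is close to $(f^*,z^*)$.
\begin{itemize}
\item[($*$)] For each $x\in X$ with $\abs x\le r_1$, there are $c'$ points $x'\in\Gamma(x)$ and unit vectors $v\in\Sigma(x')$ whose classes $[H(x,x')v]$ form a basis, with determinant bounded away from zero.
\end{itemize}
Here and below, points are identified with their coordinates in $\Phi_0$, and a point with subscript $k$ is identified with its coordinates in $\Phi_k$. Superscripts $X$ and $Y$ denote components. By (b) we may identify $T_xM/(X(x)+E^s(x))$ with $R_3$. All constants in this section are independent of $f$, $z$, $x$ and $B$.

By (F5) we may assume that $B$ is $W^s$-saturated. Let $\cC=X\oplus R_3$, let $\pi$ be the projection to $\cC$ along local stable leaves, and put $B_0=B\cap\cC$. Lebesgue measure on $\cC$ is written $\abs{\,\cdot\,}$.

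For a large integer $n$ define
$$\sigma=e^{-\kappa n/4},\qquad\rho=\sigma^{\kappa/2},\qquad\beta=\kappa^4/24,\qquad\eta_k=\sigma e^{-\mu(n-k)},\qquad w=w_n=\eta_0\sigma^\beta .$$
We write $P\lesssim Q$, or $P=\widetilde O(Q)$, when $\abs P\le Ce^{O(\eps)n}Q$. We take $\eps$ so small that each of the finitely many factors $Ce^{O(\eps)n}$ below is $o(\sigma^{-\beta/2})$. Since $\kappa\le\theta$, we may use $\kappa$ as the H\"older exponent in (F1) and (F3).

For $x\in X$ and $y\in R_3$, let $Q(x,y,t)\subset\cC$ be the product of the ball of radius $t\rho$ about $x$ and the ball of radius $tw\sigma^\beta$ about $y$. The next proposition says that $B_0$ is evenly spread across the tube of radius $w$ about $X$. It is important that its error term is purely multiplicative.

\begin{Prop}\label{p.boxes}
For large $n$, for $\abs x\le r_1$, and for $\abs y,\abs{y'}\le2w$,
$$\abs{B_0\cap Q(x,y,1)}\le(1+C\sigma^{\beta/2})\,\abs{B_0\cap Q(x,y',1+C\sigma^{\beta/2})} .$$
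\end{Prop}

\begin{proof}
By ($*$), $y'-y$ is a sum of $c'$ vectors $[H(x,x')v]$, with $x'\in\Gamma(x)$, $v\in\Sigma(x')$ and $\abs v\le Cw$. It suffices to treat one of them. So let $\abs y\le Cw$ and $1\le t\le2$, and put
$$Q=Q(x,y,t),\qquad Q'=Q(x,\,y+[Hv],\,t+\sigma^{\beta/2}).$$
We show that $\abs{B_0\cap Q}\le(1+C\sigma^{\beta/2})\abs{B_0\cap Q'}$. We thicken $Q$ along stable leaves and then move it along a path with three legs.

\smallskip
\emph{Step 1: thickening.} The set $F_1\circ\dots\circ F_n(\cC)$ is a graph over $\cC$ of slope $O(\eps)$, and it contains $X$. The same is true at the intermediate stages. For $p\in Q\cup Q'$, the local stable leaf of $p$ meets this graph at a point $\hat p$ with $\abs{\hat p-p}\le Cw$. Iterating backward inside these graphs, we get for $0\le k\le n$
$$\abs{\hat p_k^Y}\lesssim we^{(\mu-\kappa)k},\qquad\abs{\hat p_k-x_k}\lesssim\rho e^{-\kappa k}+we^{(\mu-\kappa)k}.$$
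In particular $\abs{\hat p_n-x_n}\lesssim\sigma^4$. For $\sigma\le a\le2\sigma$, define
$$\widehat Q(a)=\bigcup_{p\in Q}f^n\big(W^s_a(\hat p_n)\big),$$
where $a$ is the Riemannian radius in the leaf, and define $\widehat Q'(a)$ likewise. By (a) and (b), each $F_k$ contracts stable leaves by a factor $e^{-\mu+O(\eps)}$. So every point $q$ of either set satisfies
\begin{equation}\label{e.shadow}
\abs{q_k-x_k}\lesssim\rho,\qquad\abs{q_k^Y}\lesssim\eta_k\qquad(0\le k\le n).
\end{equation}
The stable Jacobian of $f^n$ is therefore constant on the discs $W^s_a(\hat p_n)$, up to a factor $1+\widetilde O(\rho^\kappa)$. By (F3) there is a number $c_n(x)>0$ such that
\begin{equation}\label{e.mass}
m(B\cap\widehat Q(a))=c_n(x)\,a^s\,\abs{B_0\cap Q}\,(1+O(\sigma^{\beta/2})),
\end{equation}
and the same formula holds for $Q'$.

\smallskip
\emph{Step 2: three legs.} Let $b=Tf^{-n}v$. By (d) and (e),
$$\abs{x'_n-x_n}\lesssim e^{-\lambda n},\qquad\abs b\lesssim\sigma^{1+\beta}.$$
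Take the exponential chart at $x_n$, with coordinates given by the splitting at $x_n$. Let $U$ move each point along its local unstable leaf so as to add to its $E^u$-coordinate that of $x'_n$. Let $S$ move each point along its local stable leaf so as to add to its $E^s$-coordinate that of $b$. We use these maps within distance $10\sigma$ of $x_n$. There
$$Uq-q=x'_n-x_n+\widetilde O(\sigma^\kappa e^{-\lambda n}),\qquad Sq-q=b+\widetilde O(\sigma^\kappa\abs b),$$
and these estimates hold in the chart $\Phi_n$ as well.

Both maps act by holonomy on a family of parallel planes. By (F3) they are absolutely continuous, with Jacobians $1+O(\sigma^\kappa)$. By (F5) they preserve $B$ mod $0$. Since $f$ preserves $m$, the injective map
$$\Psi=f^n\circ U^{-1}\circ S\circ U\circ f^{-n}$$
also has Jacobian $1+O(\sigma^\kappa)$. It moves points along strong leaves, so it too preserves $B$ mod $0$. By \eqref{e.mass}, it now suffices to prove that
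\begin{equation}\label{e.into}
\Psi\big(\widehat Q(\sigma)\big)\subset\widehat Q'(\sigma+\sigma^{1+\beta/2}).
\end{equation}
Given $q^0\in\widehat Q(\sigma)$, define $q^1$, $q^2$ and $q^3=\Psi q^0$ by
$$q^1_n=Uq^0_n,\qquad q^2_n=Sq^1_n,\qquad q^3_n=U^{-1}q^2_n .$$

\smallskip
\emph{Step 3: the two unstable legs nearly cancel.} For four orbits $p,p',q,q'$ of the maps $F_k$, let $e_k=\abs{(p'_k-p_k)-(q'_k-q_k)}$. Averaging $DF_k$ over the two segments and using (a), we obtain
\begin{equation}\label{e.second}
e_{k-1}\le e^{\lambda+O(\eps)}e_k+\abs{q'_k-q_k}\,\abs{p_k-q_k},
\end{equation}
provided that $\abs{q'_k-q_k}\le2$.

Apply this first to the pairs $(q^0,q^1)$ and $(x,x')$. Here $e_n\lesssim e^{-\lambda n}\sigma^\kappa$, and the last term of \eqref{e.second} is $\widetilde O(e^{-\lambda k}\rho)$. So $e_k\lesssim e^{-\lambda k}\rho$, and
$$\abs{q^1_k-q^0_k}\lesssim e^{-\lambda k},\qquad\abs{q^1_k-x'_k}\lesssim\rho .$$
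The stable leg from $q^1_k$ to $q^2_k$ then has length $\widetilde O(\eta_k)$.

Next apply \eqref{e.second} to the pairs $(q^2,q^3)$ and $(q^1,q^0)$. Again $e_n\lesssim e^{-\lambda n}\sigma^\kappa$, and the last term is now $\widetilde O(e^{-\lambda k}\sigma)$. So $e_k\lesssim e^{-\lambda k}\sigma^\kappa$, and
\begin{equation}\label{e.long}
\abs{q^3_k-q^2_k}\lesssim e^{-\lambda k},\qquad\abs{q^3_k-q^0_k}\lesssim\sigma^\kappa=\rho^2 .
\end{equation}
In particular all four orbits stay in the unit balls, so they are true orbits of $f$.

\smallskip
\emph{Step 4: the transverse displacement.} By (a) and (c), $\norm{\partial_YF_k^Y}\le e^{O(\eps)}$ and $\norm{\partial_XF_k^Y(p)}\le\abs{p^Y}$. Hence
$$\abs{(F_kp'-F_kp)^Y}\le e^{O(\eps)}\abs{(p'-p)^Y}+\abs{p^Y}\,\abs{p'-p}.$$
For the first leg, \eqref{e.shadow} and $\lambda-\mu\ge\kappa$ give
\begin{equation}\label{e.uleg}
\abs{(q^1_k-q^0_k)^Y}\lesssim e^{-\lambda n}+\sum_{j=k+1}^{n}\eta_je^{-\lambda j}\lesssim\eta_0e^{-\kappa k/2}.
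\end{equation}
So the $Y$-components of $q^1_k$ and $q^2_k$ are $\widetilde O(\eta_k)$. Then \eqref{e.uleg} also holds for the third leg, and the $Y$-component of $q^3_k$ is $\widetilde O(\eta_k)$.

Parametrize the stable leg by $[0,1]$, linearly in the $E^s$-coordinate used to define $S$. Let $\xi_k$ be its velocity in $\Phi_k$ at a given parameter. This is a stable vector of size $\widetilde O(\eta_k)$, based within $\widetilde O(\rho)$ of $x'_k$. Let $\bar\xi_k$ be its projection to $E^s(x'_k)$ along $\cC$. By (F1) and (a),
$$\xi_k-\bar\xi_k=\widetilde O(\rho^\kappa\eta_k),\qquad\bar\xi_{k-1}-DF_k(x'_k)\bar\xi_k=\widetilde O(\rho^\kappa\eta_k),\qquad\bar\xi_n-b=\widetilde O(\rho^\kappa\eta_n).$$
The last two errors are stable vectors along the orbit of $x'$, so each later step contracts them by $e^{-\mu+O(\eps)}$. Summing them and integrating over the leg, we find
\begin{equation}\label{e.sleg}
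q^2_k-q^1_k=Tf^{-k}v+\widetilde O(\rho^\kappa\eta_k).
\end{equation}

We add the three legs at the time $l=\lfloor\kappa^3n/(16\mu)\rfloor$. It satisfies $l\le n$,
$$\rho^\kappa\eta_l\le\eta_0\rho^{\kappa/2}\le\eta_0\sigma^{3\beta},\qquad e^{-\kappa l/2}\le C\sigma^{3\beta},$$
where the last inequality uses $\mu\le1/\kappa$. So \eqref{e.uleg} and \eqref{e.sleg} give
$$(q^3_l-q^0_l)^Y=(Tf^{-l}v)^Y+\widetilde O(\eta_0\sigma^{3\beta}).$$
Let $N_k=\partial_YF^Y_k(x_k)$. By (c), for $q=q^0$ and for $q=q^3$,
$$q_{k-1}^Y=N_kq_k^Y+\widetilde O(\rho\eta_k).$$
The product $N_1\cdots N_l$ is the map induced by $Tf^l$ modulo $X$, and $\norm{N_k}\le e^{O(\eps)}$. Therefore, by \eqref{e.H},
\begin{equation}\label{e.displace}
(q^3-q^0)^Y=H_lv+\widetilde O(\eta_0\sigma^{3\beta})=Hv+\widetilde O(w\sigma^{2\beta}).
\end{equation}

\smallskip
\emph{Step 5: landing.} The projection $\pi$ moves $q^0$ and $q^3$ along stable arcs of length $\widetilde O(\eta_0)$, whose directions are within $\widetilde O(\rho^\kappa)$ of $E^s(x)$. By \eqref{e.long} and \eqref{e.displace},
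$$\pi q^3-\pi q^0=\big(\widetilde O(\rho^2),\ [Hv]+\widetilde O(w\sigma^{2\beta})\big)\in X\oplus R_3 .$$
So $p'=\pi q^3$ lies in $Q'$. The points $q^3$ and $\hat p'$ lie on one local stable leaf, and their backward orbits stay within $\widetilde O(\rho)$ of each other up to time $n$. By induction on $k$, they lie on one local stable leaf at each of these times. At time $n$ their Riemannian distance is at most $\sigma+\widetilde O(\sigma^{1+\beta})$, and their distance in the leaf is larger by at most a factor $1+O(\sigma^\kappa)$. This proves \eqref{e.into}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.local}]
Consider the normalized mass of $B_0$ in a tube,
$$M_n(a)=w_n^{-c'}\,\abs{\{(x,y)\in B_0:\ \abs x\le a,\ \abs y\le w_n\}} .$$
The ratio $w_{n+1}/w_n$ is a constant less than one. Integrate the inequality of Proposition~\ref{p.boxes} over
$$\abs x\le a+\rho,\qquad\abs y\le w_n(1+\sigma^\beta),\qquad\abs{y'}\le w_{n+1}-2w_n\sigma^\beta .$$
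By Fubini's theorem, as long as $a+\rho\le r_1$,
$$M_n(a)\le(1+C\sigma^{\beta/2})\,M_{n+1}(a+3\rho).$$
Both $\sigma$ and $\rho$ decrease geometrically with $n$. So for a fixed large $n_0$,
\begin{equation}\label{e.harnack}
M_{n_0}(r_1/2)\le2\liminf_{n\to\infty}M_n(r_1).
\end{equation}

By (F5), $B$ agrees mod $0$ with a union $B^+$ of Pesin unstable manifolds. By (F4) and the Lebesgue density theorem, for almost every $z$ the density of $B$ at almost every $x\in W(z)$ equals $1_{B^+}(x)=1_{B^+}(z)$. Passing to the complement of $B$ if necessary, assume that this value is $0$. Since $B$ is $W^s$-saturated, (F3) shows that $B_0$ has density $0$ in $\cC$ at each such $x$. The number $M_n(r_1)$ is at most a constant times the integral, over $\abs x\le2r_1$, of the proportion of $B_0$ in the ball of radius $2w_n$ about $x$ in $\cC$. By dominated convergence, $M_n(r_1)\to0$.

Now \eqref{e.harnack} gives $M_{n_0}(r_1/2)=0$. By (F3), $B$ is null in the union of the local stable leaves through this tube. That union contains a ball of uniform radius about $z$.
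\end{proof}

\section{Twisting Is Generic: Proofs of Theorems A and B}\label{s.perturb}

By Lemma~\ref{l.closed}, each function $f\mapsto m(\Lambda^j(f))$ is upper semicontinuous on $\cU$. There are countably many types and indices $j$, so the common points of continuity of these functions form a residual set.

\begin{Prop}\label{p.generic}
If $f$ is such a point of continuity, then almost every point of every block of $f$ is twisting.
\end{Prop}

\begin{proof}
Suppose not. Fix the type, and let $j\ge1$ be maximal with $m(\Lambda^j(f))>0$. Choose a nonperiodic point $z^*$ of defect exactly $j$ in the support of the restriction of $m$ to $\Lambda^j(f)$. Let $\cN$ be a small neighborhood of $z^*$ in $\Lambda^j(f)$. It has positive measure. By Lemma~\ref{l.closed}, each $z\in\cN$ has defect $j$, and $\cT(z)$ is close to $\cT(z^*)$. We shall tilt the stable bundle along a hypersurface that crosses all the discs $\Gamma(z)$, $z\in\cN$, and thereby remove nearly all of $\cN$ from $\Lambda^j$.

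\smallskip
\emph{Step 1: the perturbation.} Since $G+E^s=TM$, there is $\zeta\in G(z^*)$ whose class is not in $\cT(z^*)$. Take nonzero vectors $a\in T_{z^*}\Gamma(z^*)$ and $v^*\in\Sigma(z^*)$. The three vectors $a,v^*,\zeta$ are independent. So there are volume preserving coordinates near $z^*$ such that, at $z^*$,
$$\partial_2=\zeta,\qquad dx_1(a)=dx_1(v^*)=1 .$$
Extend $x_1$ to a smooth function on $M$. By (F1) there is $k_0$ such that, for $k\ge k_0$, the function $x_1-x_1\circ f^{-k}$ has derivative at least $1/2$ on all unstable vectors near $a$. Take a small coordinate neighborhood $V$ of $z^*$ with $f^kV\cap V=\emptyset$ for $0<\abs k<k_0$.

Let $\psi$ be a smooth function with compact support in $V$ that equals $x_3$ on a smaller neighborhood $V'$ of $z^*$. The vector field $Z=(\partial_3\psi)\partial_2-(\partial_2\psi)\partial_3$ equals $\partial_2$ on $V'$, and its flow $\varphi^t$ preserves $m$ and $x_1$. Shrink $V'$ and then $\cN$. There is then an interval $J$ such that, for every $z\in\cN$, the function $x_1$ is a submersion on $\Gamma_r(z)\cap V'$ whose image contains $J$.

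Fix a smooth function $\chi$ supported in $(-1,1)$, with $\chi(0)=0$ and $\chi'(0)=1$. For $t\in J$ define
$$h(x)=\varphi^{\,\delta\ell^2\chi((x_1-t)/\ell)}(x),\qquad g=f\circ h .$$
The diffeomorphism $h$ preserves $m$ and is $O(\delta)$-close to the identity in $C^2$, uniformly in $\ell\le1$. It is supported in the slab
$$V_{t,\ell}=\{x\in V:\abs{x_1-t}\le\ell\}.$$
It fixes each point of $\{x_1=t\}$, and there $Th=\Id+\delta\ell\,Z\otimes dx_1$.

\smallskip
\emph{Step 2: the choice of $t$.} Let $\ell$ run through the numbers $2^{-i}$, and put $N=\lceil\log^2\ell\rceil$. For each $z\in\cN$, choose measurably points $z^i\in\Gamma_r(z)$ and vectors $v^i\in\Sigma(z^i)$, $1\le i\le c'-j$, such that the classes $[H(z,z^i)v^i]$ form a basis of $\cT(z)$. Call the pair $(z,t)$ \emph{clean} if there is $z'\in\Gamma_r(z)\cap V'$ with $x_1(z')=t$ such that, for all small $\ell$,
\begin{itemize}
\item[(1)] $f^kz$ and all the $f^kz^i$ lie outside $V_{t,\ell}$ for $\abs k\le N$;
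\item[(2)] $f^kz'$ lies outside $V_{t,\ell}$ for $0<\abs k\le N$.
\end{itemize}

Almost every pair is clean. For fixed $z$, condition (1) excludes a set of $t$ of measure $O(N\ell)$, which is summable. For (2), let $R_\ell$ be the set of $p\in V$ such that $f^kp\in V$ and $\abs{x_1(f^kp)-x_1(p)}\le\ell$ for some $k$ with $0<\abs k\le N$. Only $\abs k\ge k_0$ can occur. For $k\ge k_0$, the set where $\abs{x_1-x_1\circ f^{-k}}\le\ell$ has leaf volume $O(\ell)$ in each unstable plaque of $V$. By (F3) and the invariance of $m$, it follows that $m(R_\ell)=O(N\ell)$. So almost every point lies in only finitely many $R_\ell$. By (F4), for almost every $z$ this holds at almost every point of $\Gamma(z)$. Since $x_1$ is a submersion, almost every $t\in J$ is its value at such a point of $\Gamma_r(z)\cap V'$.

The set of clean pairs is a projection of a Borel set, up to a null set, so it is measurable. By Fubini's theorem we can fix $t$ such that $(z,t)$ is clean for almost every $z\in\cN$.

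\smallskip
\emph{Step 3: the defect drops.} Fix a small $\delta>0$ and a clean pair $(z,t)$, with its point $z'$. We claim that $z\notin\Lambda^j(g)$ for all small $\ell$. We may assume that $z\in\Lambda(g)$.

Every quantity that is exponentially small in $N$ is $o(\ell)$. By (F2), the bundle $E^s_g$ is within $o(\ell)$ of $E^s_f$ at $z$ and at the $z^i$. At $z'$ it is within $o(\ell)$ of
$$E'=(\Id-\delta\ell\,Z\otimes dx_1)\,E^s_f(z').$$
Now apply Lemma~\ref{l.memory}, the H\"older continuity of $E^s_g$, and the transversality of $G$ and $E^s$. They show that $\cT^g(z)$ contains vectors within $o(\ell)$ of the $[H(z,z^i)v^i]$. They also show that it contains a vector within $o(\ell)$ of $[H(z,z')v']$, for any bounded choice of $v'\in G(z')\cap E'$. Here $H$, $G$ and the brackets refer to $f$.

Take $v\in\Sigma(z')$ with $dx_1(v)=1$. Write $Z(z')=Z_G+Z_s$, where $Z_G\in G(z')$ is close to $\zeta$ and $Z_s\in E^s_f(z')$. Let $\alpha=\delta\ell+O(\ell^2)$ solve $\alpha=\delta\ell(1+\alpha\,dx_1(Z_s))$. Then
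$$v'=(\Id-\delta\ell\,Z\otimes dx_1)(v+\alpha Z_s)=v-\alpha Z_G$$
belongs to $G(z')\cap E'$. The class $[H(z,z')v]$ is a fixed linear combination of the $[H(z,z^i)v^i]$. Subtracting this combination and dividing by $\alpha$, we see that $\cT^g(z)$ contains a vector within $o(1)$ of $[H(z,z')Z_G]$.

The map $H(z^*,z^*)$ is the quotient map. So if $V'$ and $\cN$ were chosen small enough, then $[H(z,z')Z_G]$ is close to the class of $\zeta$ and does not lie in $\cT(z)$. Hence $\dim\cT^g(z)\ge c'-j+1$ for small $\ell$, which proves the claim.

\smallskip
It follows that $m(\Lambda^j(g)\cap\cN)\to0$ as $\ell\to0$, for each small $\delta$. So there is a sequence $g\to f$ along which this measure tends to $0$. By Lemma~\ref{l.closed}, $m(\Lambda^j(g)\setminus\Lambda^j(f))\to0$ as well. Therefore
$$\limsup m(\Lambda^j(g))\le m(\Lambda^j(f))-m(\cN),$$
which contradicts continuity at $f$.
\end{proof}

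\begin{proof}[Proof of Theorem B]
The property in the theorem is open, so we need only find it in a given nonempty open set $\cU$. Passing to inverses exchanges $u$ and $s$, changes the sign of $I$, and preserves Pinsker sets. By Theorem C we may thus assume, after shrinking $\cU$, that $I>0$ on $\cU$ and that (F1)--(F3) hold uniformly there.

Let $f^*\in\cU$ be as in Proposition~\ref{p.generic}. Some block $\Lambda(f^*)$ has positive measure. Choose a twisting point $z^*$ in the support of the restriction of $m$ to this block. Let $R$ be given by Theorem~\ref{t.local}, and let $V$ be an open ball about $z^*$, of radius less than $R/2$, inside the neighborhood of $z^*$ in that theorem.

The function $g\mapsto m(\Lambda(g))$ is continuous at $f^*$, while $g\mapsto m(\Lambda(g)\setminus V)$ is upper semicontinuous. Hence $m(\Lambda(g)\cap V)>0$ for all $g$ near $f^*$. Given a Pinsker set of such a $g$, Theorem~\ref{t.local} applies at some $z\in V$, and the ball of radius $R$ about $z$ contains $V$.
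\end{proof}

\begin{proof}[Proof of Theorem A]
Inside any nonempty open subset of $\mathcal O$, take $\mathcal V$ and $V$ as in Theorem B. Let $f\in\mathcal V$ be accessible. Each point of $M$ is joined to the center of $V$ by a path along strong leaves of $f$. By (F1) and the compactness of $M$, for every $g$ in a neighborhood of $f$, each point of $M$ is joined to some point of $V$ by a path along strong leaves of $g$.

Let $B$ be a Pinsker set of such a $g\in\mathcal V$. After passing to the complement, we may assume that $B$ is null in $V$. Let $O$ be the set of points that have a neighborhood in which $B$ is null. By (F3) and (F5), $O$ is saturated by both strong foliations. It contains $V$, so $O=M$ and $m(B)=0$. Thus $g$ has the Kolmogorov property.
\end{proof}

\begin{Rmk}
Two derivatives are used at full strength twice. In Section~\ref{s.unbalance}, a perturbation at scale $\ell$ tilts tangent planes by an angle of order $\ell$, so its effect of order $\ell^2$ exceeds the error caused by returns. In \eqref{e.H}, the Lipschitz continuity of $Tf$ lets any excess of $\lambda$ over $\mu$, however small, make the series converge. If $Tf$ were only $\alpha$-H\"older, the same estimate would need $\alpha\lambda>\mu$. So the argument leaves two questions open.
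\begin{itemize}
\item[(a)] Does Theorem A hold in the $C^r$ topology for $1<r<2$?
\item[(b)] Is every accessible element of $\cP$ ergodic?
\end{itemize}
\end{Rmk}

\end{document}
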